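\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\pl}{\langle\!\langle}
\newcommand{\pr}{\rangle\!\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}

\begin{document}
\title{On the growth of the Fabrykowski-Gupta group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the growth function of the Fabrykowski-Gupta group lies
between $\exp\bigl(n/(\log n\log\log n)\bigr)$ and $\exp(n/\log n)$.

In particular, it eventually exceeds $\exp(n^\alpha)$ for every
$\alpha<1$.
\end{abstract}

\maketitle

\section{Introduction}
The Fabrykowski-Gupta group~\cite{fg1,fg2} is one of the earliest groups
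of intermediate growth found after those of
Grigorchuk~\cite{grigorchuk}. Write $f\lesssim g$ if, for some constant
$C$, we have $f(n)\le g(Cn)$ for all large $n$. Bartholdi and
Pochon~\cite{bp} showed that its growth function $\gamma$ satisfies
$$
\exp\bigl(n^{\log 3/\log 6}\bigr)\lesssim\gamma(n)\lesssim
\exp\Bigl(\frac{n(\log\log n)^2}{\log n}\Bigr).
$$
Francoeur~\cite{francoeur} extended their proof of subexponential growth
to a large family of spinal groups. To our knowledge, neither bound has
been improved.

These bounds leave the growth exponent anywhere between $0.613$ and $1$.
As recalled in~\cite{bp}, an upper bound of the form $\exp(n^\alpha)$ was
announced in~\cite{fg1}, with an incomplete proof. Brieussel, Godin and
Mohammadi~\cite{bgm} suggested instead that the exponent is $1$, and
that the growth could be essentially $\exp(n/\log n)$. We confirm this.

\begin{theorem}\label{growth}
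The growth function of the Fabrykowski-Gupta group satisfies
$$
\exp\Bigl(\frac{n}{\log n\,\log\log n}\Bigr)\lesssim\gamma(n)\lesssim
\exp\Bigl(\frac{n}{\log n}\Bigr).
$$
\end{theorem}

Thus $\log\gamma(n)=n/(\log n)^{1+o(1)}$, and no upper bound
$\exp(n^\alpha)$ with $\alpha<1$ holds.

The first automaton group of subexponential growth known to grow faster
than every such function is Grigorchuk's group $G_{(01)^\infty}$.
Erschler~\cite{erschler} placed its growth between
$\exp(n/\log^{2+\epsilon}n)$ and $\exp(n/\log^{1-\epsilon}n)$. Her lower
bound comes from random walks with non-trivial Poisson boundary, as does
that of Erschler and Zheng~\cite{ez} for the first Grigorchuk group.

Our lower bound is obtained by an explicit construction of short words.
It uses a filtration of the kind introduced by
Kaloujnine~\cite{kaloujnine} for Sylow subgroups of symmetric groups, and
descends this filtration by means of commutators. Such a descent is the
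principle of the Solovay-Kitaev procedure, which
Bradford~\cite{bradford1,bradford2} applied to the diameters of quotients
of branch groups, including the present one. The main difficulty here is
that we cannot afford to lose a constant factor at each step. The upper
bound refines the length reduction arguments of~\cite{grigorchuk,bp}.

Our two bounds on $\log\gamma(n)$ still differ by a factor $\log\log n$,
and we have not been able to settle the following.

\begin{question}
Is $\exp(n/\log n)\lesssim\gamma(n)$?
\end{question}

\section{Settings}

\subsection{The Fabrykowski-Gupta group}
Let $A=\Z/3\Z=\{0,1,2\}$, and let $\sigma$ be the permutation
$c\mapsto c+1$ of $A$. Automorphisms of the tree $A^*$ act on the right.
We write $g|_v$ for the state of $g$ at a vertex $v$, so that
$(gh)|_v=g|_v\,h|_{v^g}$, and we write $g=\pl g|_0,g|_1,g|_2\pr\pi$ if
$g$ acts on the first level by $\pi$. The Fabrykowski-Gupta group $G$ is
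generated by the two elements of order three
\begin{equation}\label{rec1}
a=\pl1,1,1\pr\sigma,\qquad t=\pl a,1,t\pr.
\end{equation}
Modulo $3$, the exponent sum of $a$ in a word is determined by the action
on the first level, and that of $t$ is the sum of the exponent sums of
$a$ in the three states. Hence $G/G'\cong(\Z/3\Z)^2$.

As in~\cite{bp}, let $\ell(g)$ be the least number of letters $t^{\pm1}$
in a word representing $g$. We take
$\gamma(n)=\#\{g\mid\ell(g)\le n\}$, which is equivalent to the usual
growth function. Put
$$
\ell_s(g)=\sum_{v\in A^s}\ell(g|_v).
$$
The conjugate $t_c=a^{-c}ta^c$ has state $t$ at $c-1$, state $a$ at $c$
and state $1$ at $c+1$. A shortest word for $g$ is a product of $\ell(g)$
letters $t_c^{\pm1}$, consecutive indices being distinct, and of a power
of $a$. Therefore
\begin{equation}\label{contract}
\ell_{s+1}(g)\le\ell_s(g)\qquad\text{and}\qquad
\ell(g|_c)\le\lceil\ell(g)/2\rceil\quad(c\in A).
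\end{equation}

\subsection{The adding machine}
Set $\tau=ta$. We change the basis of the tree (see~\cite{nek}) by
conjugating $G$ by the automorphism $h=\pl ah,h,h\pr$. This replaces
$g|_c$ by $b_c\,g|_c\,b_{c^g}^{-1}$, where $(b_0,b_1,b_2)=(a^{-1},1,1)$,
and the recursion becomes
\begin{equation}\label{rec2}
a=\pl a^{-1},1,a\pr\sigma,\qquad t=\pl a,1,t\pr,\qquad
\tau=\pl1,1,\tau\pr\sigma.
\end{equation}
On any level, the states of $g$ for \eqref{rec1} and for \eqref{rec2}
agree up to their order and to multiplication on both sides by powers of
$a$. So $\ell_s$ is unchanged and \eqref{contract} remains valid.
\emph{We use \eqref{rec2} unless otherwise stated.}

Identify the vertex $c_0\cdots c_{j-1}$ with the residue $\sum c_i3^i$
modulo $3^j$. Then $G$ acts on the $3$-adic integers $\Z_3$, and $\tau$
is the map $\xi\mapsto\xi+1$. We denote the ternary digits of $\xi$ by
$\xi_0,\xi_1,\dots$.

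Let $\chi\colon G\to\Z/3\Z$ be the homomorphism with $\chi(a)=1$ and
$\chi(\tau)=0$. Note that $\ell(g)$ is also the least number of letters
$\tau^{\pm1}$ in a word in $a^{\pm1},\tau^{\pm1}$ representing $g$.

\section{Growth of groups of piecewise translations}

Let $p\ge1$, and let $\phi\colon\Z_3\to\Z$ have period $3^{p-1}$. The
\emph{move} $[p,\phi]$ is the permutation
$$
\xi\mapsto\xi+3^p\phi(\xi)
$$
of $\Z_3$. It preserves congruence modulo every power of $3$, and its
inverse is $[p,-\phi]$. Let $H$ be the group generated by all moves.
Throughout this section $k=10$ and $B=3^k$, and intervals are intervals
of integers.

\begin{proposition}\label{lower}
Let $\ell\colon H\to\mathbb N$ be symmetric and subadditive, with
$\ell(1)=0$. Suppose that there is a constant $K_0$ such that
\begin{equation}\label{hyp}
\ell([p,\phi])\le K_0\,3^p\,(2/3)^d\,\|\phi\|
\end{equation}
whenever $\phi$ depends only on $d$ consecutive digits
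$\xi_e,\dots,\xi_{e+d-1}$ with $e+d<p$. Here $\|\phi\|$ is the sum of
$|\phi|$ over the $3^d$ values of these digits.

Then there is a constant $C$ such that, for every $i\ge2$, the group $H$
contains at least $3^{B^i}$ elements of length at most $CB^i\,i\log i$.
\end{proposition}

\begin{remark}
We encode information in elements of $H$, and keep track of the length
spent per ternary symbol. Conjugating a move $z$ by $w$ copies the
information in $w$ to a deeper digit. Forming $wzw^{-1}$ would double the
cost at every step, so we use products $w_1z_1w_2z_2\cdots$ instead.
These leave an unwanted factor $w_1w_2\cdots$, which lies in a much
smaller subgroup. It is corrected by a final factor which itself carries
information, so that almost nothing is wasted.
\end{remark}

\subsection{Depth and frames}
Every function $F\colon\Z_3\to\F_3$ of period $3^e$ is uniquely a linear
combination of the functions $\binom{\xi}{m}$ with $0\le m<3^e$. Let
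$\deg F$ be the largest $m$ that occurs, with $\deg0=-\infty$. We have
$\deg FF'\le\deg F+\deg F'$. We shall use Lucas's congruence
$\binom\xi m\equiv\prod_i\binom{\xi_i}{m_i}\pmod 3$.

The \emph{displacement} $f(\xi)=\xi^g-\xi$ of an element $g\in H$ is a
finite sum $\sum_{p\ge1}3^p\phi_p(\xi)$, with $\phi_p$ of period
$3^{p-1}$. So for $i\ge1$ the digit $f_i(\xi)\in\F_3$ of $f(\xi)$ has
period $3^{i-1}$. If $g\ne1$, its \emph{leading digit} is the least $p$
with $f_p\ne0$, and its \emph{depth} is
$$
\nu(g)=3^p-\deg f_p\in(2\cdot3^{p-1},3^p].
$$
Put $\nu(1)=\infty$ and $\Gamma_n=\{g\in H\mid\nu(g)\ge n\}$. We write
$F\circ h$ for $\xi\mapsto F(\xi^h)$.

\begin{lemma}\label{depth}
\begin{enumerate}
\item Let $h\in H$ have leading digit $p$, and let $\deg F=m$. Then
$\deg(F\circ h-F)\le m-\nu(h)$. Equality holds if $m\ge3^p$ and $3^{p-1}$
divides $m$.
\item The $\Gamma_n$ are normal subgroups of $H$, and
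$[\Gamma_n:\Gamma_{n+1}]\le3$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $f$ be the displacement of $h$. We have $f_i=0$ for $i<p$ and
$\deg f_p=3^p-\nu(h)$, while $\deg f_i<3^{i-1}<3^i-\nu(h)$ for $i>p$. By
Lucas's congruence, $\deg\binom{f}{l}\le l-\nu(h)$ for all $l\ge1$, with
strict inequality unless $l=3^p$. The identity
$$
\binom{\xi+f(\xi)}m-\binom\xi m=\sum_{l=1}^m\binom{f(\xi)}l\binom\xi{m-l}
$$
gives the inequality. It also shows that, for $m\ge3^p$, the function
$F\circ h-F$ is a non-zero multiple of $f_p\binom\xi{m-3^p}$ plus terms
of degree less than $m-\nu(h)$. If $3^{p-1}$ divides $m$, then
$\binom\xi j\binom\xi{m-3^p}=\binom\xi{j+m-3^p}$ in $\F_3$ for all
$j<3^{p-1}$, again by Lucas's congruence. This gives equality.

(2) The elements whose displacement is divisible by $3^p$ form a
subgroup, on which $g\mapsto f_p$ is additive. For $s\in H$, replacing
$g$ by $sgs^{-1}$ replaces $f_p$ by $f_p\circ s$, because the
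displacement of $s^{-1}$ has period $3^{p-1}$ modulo $3^{p+1}$. By (1),
this does not change the degree. Both claims follow.
\end{proof}

Put $\nu(g,g')=\nu(g^{-1}g')$. By normality,
$$
\nu(gh,g'h')\ge\min\{\nu(g,g'),\nu(h,h')\},
$$
with equality if the two numbers on the right differ.

A \emph{frame} on a finite set $D$ of positive integers is a map
$w\colon\F_3^D\to H$ such that
$$
\nu\bigl(w(\omega),w(\omega')\bigr)=\min\{n\in D\mid\omega_n\ne\omega'_n\}
\qquad\text{for all }\omega\ne\omega'.
$$
In particular, frames are injective. For any map $w$ to $H$, we write
$\ell(w)$ for the largest length of a value of $w$. The following facts
are immediate.
\begin{itemize}
\item If $w,w'$ are frames on disjoint sets $D,D'$, then
$(\omega,\omega')\mapsto w(\omega)w'(\omega')$ is a frame on
$D\sqcup D'$. We denote it by $ww'$.
\item A frame on a subset of $[1,n]$ remains a frame if its values are
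changed modulo $\Gamma_{n+1}$.
\item If $z\ne1$ is a move, then $1,z,z^{-1}$ are the values of a frame
on $\{\nu(z)\}$.
\end{itemize}

\begin{lemma}\label{transport}
For $1\le j\le M$, let $w_j$ be a frame on $D_j\subset[1,3^{q_j}]$, with
$q_j\ge1$. Let $z_j=[p,\phi_j]$ be a move such that $\phi_j\bmod3$ has
degree $m_j$, and put $\nu_j=3^p-m_j$. Suppose that $m_j\ge3^{q_j}$, that
$3^{q_j-1}$ divides $m_j$, that $\nu_1<\dots<\nu_M$, and that the sets
$\nu_j+D_j$ are disjoint. Then
$$
v=w_1z_1\cdots w_Mz_M\,(w_1\cdots w_M)^{-1}
$$
is a frame on $\bigsqcup_j(\nu_j+D_j)$.
\end{lemma}
\begin{proof}
Put $s_j=w_1\cdots w_j$. Then $v=\prod_js_jz_js_j^{-1}$, so the
displacement of $v$ is $3^p\sum_j\phi_j\circ s_j$ modulo $3^{p+1}$.

Take two distinct arguments, and mark with a prime the values at the
second one. Let $n_j=\nu(w_j,w_j')$. The minimum $n$ of the numbers
$\nu_j+n_j$ is attained at a single index $j_0$, and we must show that
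$\nu(v,v')=n$.

We have $\nu(s_j,s_j')\ge\min_{i\le j}n_i$, and
$\nu_j+n_i>\nu_i+n_i\ge n$ whenever $i<j$ and $n_i$ is finite. It follows
that $\nu_j+\nu(s_j,s'_j)>n$ for $j\ne j_0$, and that
$\nu(s_{j_0},s'_{j_0})=n_{j_0}$. Apply Lemma~\ref{depth}(1) with
$h=s_j^{-1}s_j'$. Modulo $3$, the function
$\phi_j\circ s_j'-\phi_j\circ s_j=(\phi_j\circ h-\phi_j)\circ s_j$ has
degree less than $3^p-n$ for $j\ne j_0$, and exactly $3^p-n$ for $j=j_0$.
\end{proof}

\subsection{Tilings}
Let $H_j$ be the subgroup generated by the moves $[ik+1,\phi]$ with
$0\le i\le j$. It contains every move $[p,\phi]$ with $p>jk$ and $\phi$
of period $B^j$. The displacements of its elements have the form
$\sum_{i\le j}3B^i\phi_i$, with $\phi_i$ of period $B^i$. So the depths
of its non-trivial elements lie in
$$
\D_j=\bigcup_{p\ge1}\bigl(3^p-B^{\min\{j,\lfloor(p-1)/k\rfloor\}},\,3^p\bigr].
$$
Put $\D_j(l)=\D_j\cap[1,3^l]$ and $N_j(l)=\#\D_j(l)$, with $N_j(l)=0$ for
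$j<0$. Define also
$$
E_j=(0,B^j],\qquad S_j=\D_j(jk),\qquad P_j=E_j\setminus S_j,
$$
and $E_j^-=(0,B^j-B^{j-1}]$ for $j\ge1$. Thus $S_0=\emptyset$ and
$P_0=E_0=\{1\}$. For $j\ge1$ and $l>jk$, we have
\begin{align}
S_j&=\D_{j-1}(jk)=S_{j-1}\sqcup\bigsqcup_{e=1}^k\bigl((3^e-1)B^{j-1}+E_{j-1}\bigr),\label{S}\\
\D_j(l)&=\D_{j-1}(jk)\sqcup\bigsqcup_{p=jk+1}^l(3^p-B^j+E_j),\label{crude}\\
\D_j(l)&=\D_{j-1}(l)\sqcup\bigsqcup_{p=jk+1}^l(3^p-B^j+E_j^-).\label{fine}
\end{align}
The two \emph{tiles of rank $j$} are
$$
T_j=S_j\sqcup(2B^j+E_j)=\D_j(jk+1)\qquad\text{and}\qquad
T_j'=S_j\sqcup(2B^j+P_j).
$$
Note that $B^j=\#T_j'\le\#T_j$.

Let $\lambda_i\in[0,\infty]$ be the least number such that every tile $T$
of rank $j\le i$ carries a frame $w$ with values in $H_j$ and
$\ell(w)\le\lambda_i\#T$. Put $\lambda_{-1}=0$. Since $T_0=T_0'=\{3\}$,
the move $[1,1]$ shows that $\lambda_0$ is finite.

\begin{lemma}\label{tiling}
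There is a constant $K\ge2K_0$ with the following property. Let $i\ge1$
with $\lambda_{i-1}<\infty$, let $l>ik$, and let
$X\in\{E_i,E_i^-,P_i\}$. Then there are a frame $v$ on
$$
Y=\bigsqcup_{p=ik+1}^l(3^p-B^i+X)
$$
with values in $H_i$, and a map $s\colon\F_3^Y\to H_{i-1}$, such that the
pointwise product $vs$ and the map $s$ satisfy
$$
\ell(vs)\le\lambda_{i-1}\#Y+K3^l,\qquad \ell(s)\le\lambda_{i-1}\#Y.
$$
\end{lemma}
\begin{proof}
We first tile $X$. Cut $E_i$ into the \emph{layers} $bB^{i-1}+E_{i-1}$,
for $0\le b<B$. By \eqref{S}, the set $X$ meets layer $0$ in $E_{i-1}$ or
$P_{i-1}$, and each other layer is either contained in $X$ or disjoint
from it. Let $L$ be the set of $b\ge1$ whose layer is contained in $X$.
Whenever $b,b+2\in L$, place the tile
$$
bB^{i-1}+T'_{i-1}\quad\text{if }b+4\in L,\qquad\qquad
bB^{i-1}+T_{i-1}\quad\text{otherwise.}
$$
It occupies a copy of $S_{i-1}$ in layer $b$, and a copy of $P_{i-1}$,
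respectively $E_{i-1}$, in layer $b+2$. These tiles are disjoint, and
they fill every layer $b\in L$ with $b-2\in L$. What remains of $X$ is a
copy of $E_{i-1}$ or of $P_{i-1}$ in each of a few layers, whose indices
belong to
$$
Z=\{0,1,2\}\cup\{3^e+1\mid1\le e<k\}.
$$
Repeat the procedure in each of these copies, until only points remain.

Fix $p>ik$. We obtain a partition of $3^p-B^i+X$ into translated tiles
$3^p-m+T$ and points $3^p-m$. For a tile $T$ of rank $j<i$,
$$
m=(B-b_j)B^j+\sum_{h=j+1}^{i-1}(B-1-b_h)B^h,\qquad 1\le b_j\le B-3,\quad b_h\in Z.
$$
So $B^j$ divides $m$, we have $3B^j\le m<B^i$, and different tiles have
different values of $m$. For a point,
$m=\sum_{h=0}^{i-1}(B-1-b_h)B^h$ with all $b_h\in Z$.

To each tile and each point, attach the move $[p,\beta_m]\in H_i$, where
$\beta_m$ is the lift of $\binom\xi m\bmod3$ to $\{0,\pm1\}$. We bound
the total length of these moves. By Lucas's congruence, the number of
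$c\in[0,B)$ with $\binom c{B-1-b}\not\equiv0\pmod3$ is the product of the
numbers $1+\beta$, for $\beta$ running over the ternary digits of $b$.
This is at most $4$ when $b\in Z$. For a tile of rank $j$, the function
$\beta_m$ therefore depends only on $\xi_{jk},\dots,\xi_{ik-1}$ and
satisfies $\|\beta_m\|\le4^{i-1-j}B$. There are at most
$(\#Z)^{i-1-j}B$ such tiles. Now
$$
\theta:=4\,\#Z\,(2/3)^k=48\,(2/3)^{10}<1.
$$
By \eqref{hyp}, the moves attached to tiles of rank $j$ have total length
at most $K_0B^2\theta^{i-1-j}3^p$. In the same way, those attached to
points have total length at most $K_0\theta^i3^p$. Summing over $j$ and
over $p\le l$ gives at most $K3^l$, for a suitable constant $K$.

For fixed $p$, list the tiles by decreasing $m$. Let $w_1,\dots,w_M$ be
frames on them as in the definition of $\lambda_{i-1}$, and let
$z_1,\dots,z_M$ be their moves. Let $u$ be the product of the one-point
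frames given by the moves attached to the points. Put
$$
s_p=w_1\cdots w_M,\qquad v_p=u\,w_1z_1\cdots w_Mz_M\,s_p^{-1}.
$$
Lemma~\ref{transport} applies, with $q=jk+1$ for a tile of rank $j$. It
shows that $v_p$ is a frame on $3^p-B^i+X$.

Finally put $s=\prod_ps_p$ and $v=\bigl(\prod_pv_ps_p\bigr)s^{-1}$, the
products being taken by increasing $p$. The length bounds are clear. The
map $v$ is the product of the $v_p$, each conjugated by an element that
depends only on the coordinates belonging to smaller values of $p$. If
two arguments first differ among the coordinates belonging to $p$, then
the earlier factors agree, the two values of $v_p$ are conjugated by the
same element, and the later factors lie in $\Gamma_{3^p+1}$. Hence $v$ is
a frame.
\end{proof}

Let $R_j(l)$ be the least number such that every coset of
$H_j\cap\Gamma_{3^l+1}$ in $H_j$ contains an element of length at most
$R_j(l)$.

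\begin{lemma}\label{cover}
Let $j\ge0$ with $\lambda_{j-1}<\infty$, and let $l>jk$. Then $\D_j(l)$
carries a frame $w$ with values in $H_j$ and $\ell(w)\le R_j(l)$.
Moreover, for every $r\ge0$,
$$
R_j(l)\le\lambda_{j-1}\bigl(N_j(l)+N_{j-r}(l)\bigr)+(r+2)K3^l.
$$
\end{lemma}
\begin{proof}
By Lemma~\ref{depth}(2), there are at most $3^{N_j(l)}$ cosets. So any
frame on $\D_j(l)$ with values in $H_j$ meets each coset exactly once,
and its length is an upper bound for $R_j(l)$. Replacing its values by
shortest representatives gives the first claim. It therefore suffices to
construct frames satisfying the displayed bound. We use induction on $j$.

For $j=0$, take the translations by $\sum_{p=1}^l\omega_p3^p$, with
$\omega_p\in\{0,\pm1\}$. They have length at most $K3^l$.

Let $j\ge1$ and $r=0$. Lemma~\ref{tiling} with $X=E_j$ gives a frame
$v=(vs)s^{-1}$ of length at most $2\lambda_{j-1}\#Y+K3^l$. By induction,
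$\D_{j-1}(jk)$ carries a frame of length at most
$2\lambda_{j-1}N_{j-1}(jk)+2K3^{jk}$. By \eqref{crude}, their product is
a frame on $\D_j(l)$ of length at most $2\lambda_{j-1}N_j(l)+2K3^l$.

Let $j\ge1$ and $r\ge1$. Take $v,s$ from Lemma~\ref{tiling} with
$X=E_j^-$, and let $w$ be a frame on $\D_{j-1}(l)$ with values in
$H_{j-1}$. For each pair of arguments $(\omega,\omega')$, choose
$h\in H_{j-1}$ of length at most $R_{j-1}(l)$ such that
$$
s(\omega)h\equiv w(\omega')\pmod{\Gamma_{3^l+1}}.
$$
Then $vsh\equiv vw$, so $vsh$ is a frame on $\D_j(l)$ by \eqref{fine}.
Hence
$$
R_j(l)\le\lambda_{j-1}\bigl(N_j(l)-N_{j-1}(l)\bigr)+K3^l+R_{j-1}(l),
$$
and we conclude by the bound for $j-1$ and $r-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
Let $i\ge1$ with $\lambda_{i-1}<\infty$. Let $r\ge1$, and put
$\epsilon=(rk+2)B^{-r}$, so that $N_{i-r}(ik+1)\le\epsilon B^i$. We claim
that each tile $T$ of rank $i$ carries a frame with values in $H_i$ and
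of length at most
$$
\lambda_{i-1}(\#T+\epsilon B^i)+3(r+2)KB^i.
$$
For $T_i$, this is Lemma~\ref{cover} with $l=ik+1$.

For $T_i'$, take $v,s$ from Lemma~\ref{tiling} with $X=P_i$ and $l=ik+1$,
and a frame $w$ on $S_i=\D_{i-1}(ik)$ with values in $H_{i-1}$. For each
pair of arguments, choose $h\in H_{i-1}$ of length at most $R_{i-1}(ik)$
with $sh\equiv w$ modulo $\Gamma_{B^i+1}$. Put $n=3B^i-B^{i-1}$. The set
$\D_{i-1}$ does not meet $(B^i,n]$, so this congruence holds modulo
$\Gamma_{n+1}$. By \eqref{S} we have $T_i'\subset[1,n]$, so $vsh$ is a
frame on $T'_i$. By Lemma~\ref{cover}, applied with $i-1$ and $r-1$, its
length is at most
$$
\lambda_{i-1}\#P_i+3KB^i+\lambda_{i-1}(\#S_i+\epsilon B^i)+(r+1)KB^i.
$$
This proves the claim.

Since $\#T\ge B^i$, we get
\begin{equation}\label{price}
\lambda_i\le(1+\epsilon)\lambda_{i-1}+3(r+2)K.
\end{equation}
Choose $r=\lceil\log_2(i+1)\rceil$. Then
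$\epsilon\le4^{-r}\le(i+1)^{-2}$, so the product of the factors
$1+\epsilon$ over all $i$ converges, and $\lambda_i=O(i\log i)$. A frame
on $T_i'$ now provides $3^{B^i}$ distinct elements of length at most
$\lambda_iB^i$.
\end{proof}

The growth of $r$ with $i$ in \eqref{price} is the only source of the
factor $\log\log n$ in Theorem~\ref{growth}.

\section{Growth of the Fabrykowski-Gupta group}
From now on, $\ell$ is again the length on $G$, and $C$ denotes absolute
constants whose value may change from line to line. A word in $a^{\pm1}$
and $\tau^{\pm1}$ is written
\begin{equation}\label{word}
W=\tau^{x_0}a^{e_1}\tau^{x_1}\cdots a^{e_m}\tau^{x_m},\qquad
e_j=\pm1,\quad x_j\in\Z.
\end{equation}
The factors $\tau^{x_j}$ are its \emph{runs}. Its \emph{size} is $m+1$
plus the total number of ternary digits of the $|x_j|$, where $0$ has no
digits. Let $\kappa(g)$ be the least size of a word representing $g$. A
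list of words of total size at most $M$ can be written as a string of
length at most $CM$ over a fixed finite alphabet, so there are at most
$\exp(CM)$ such lists.

\subsection{Proof of Theorem~\ref{growth}}
The theorem follows from Proposition~\ref{lower} and the next result.

\begin{proposition}\label{structure}
\begin{enumerate}
\item The group $G$ contains $H$, and $\ell$ satisfies \eqref{hyp} with
$K_0=8$.
\item If $n\ge2$ and $\ell(g)\le n$, then
$$
\sum_{v\in A^2}\kappa(g|_v)\le C\log n+
C\sum_{i\ge1}i2^{-i}\bigl(\ell(g)-\ell_{(i+1)^2+2}(g)\bigr).
$$
\end{enumerate}
\end{proposition}

Indeed, by (1) and Proposition~\ref{lower}, we have
$\gamma(n)\ge3^{B^i}$ as soon as $n\ge CB^ii\log i$. For large $n$, the
largest such $i$ satisfies $B^i\ge n/(C\log n\log\log n)$. This is the
lower bound.

For the upper bound, let $\ell(g)\le n$, let
$J=\lceil\frac12\log_3n\rceil$, and put
$$
Q_j=\sum_{i\ge1}i2^{-i}\bigl(\ell_j(g)-\ell_{j+(i+1)^2+2}(g)\bigr).
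$$
For every $s$ we have $\sum_{j<J}(\ell_j(g)-\ell_{j+s}(g))\le sn$. Hence
$\sum_{j<J}Q_j\le Cn$, and some $j<J$ satisfies $Q_j\le Cn/J$. Applying
(2) to the $3^j\le\sqrt n$ states of $g$ on level $j$, we get
$$
\sum_{v\in A^{j+2}}\kappa(g|_v)\le C\sqrt n\log n+CQ_j\le\frac{Cn}{\log n}.
$$
The element $g$ is determined by $j$, by its states on level $j+2$, and
by its action on that level. There are at most $3^{9\sqrt n}$
possibilities for this action. So $\gamma(n)\le\exp(Cn/\log n)$. \qed

\subsection{Short lifts}
For an automorphism $g$ of the tree, let $\Delta(g)=\pl g,g,g\pr$. Let
$\iota_v(g)$ be the automorphism that acts as $g$ below the vertex $v$
and trivially elsewhere. Part (1) of the next lemma uses the same
substitution as the lower bound of~\cite{bp}. The point of part (2) is
that copying an element to all $3^e$ vertices of a level multiplies its
length by only $O(3^e)$.

\begin{lemma}\label{lifts}
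\begin{enumerate}
\item If $g\in G'$, then $\iota_v(g)\in G'$ and
$\ell(\iota_v(g))+1\le2^{|v|}(\ell(g)+1)$.
\item If $g\in\ker\chi$, then $\Delta^e(g)\in G$ and
$\ell(\Delta^e(g))\le6\cdot3^e\ell(g)$ for all $e\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) It suffices to treat $|v|=1$. Put $t'=a^{-1}ta$; by \eqref{rec2},
$t'=\pl t',a,1\pr$. Write $g=w(a,t')$, with $\ell(g)$ letters
$t'^{\pm1}$ and at most $\ell(g)+1$ letters $a^{\pm1}$. Both exponent
sums of $w$ vanish modulo $3$, so
$$
w(t,t')=\pl w(a,t'),\,w(1,a),\,w(t,1)\pr=\iota_0(g).
$$
This element lies in $G'$ and has length at most $2\ell(g)+1$.
Conjugating $\iota_0(g)$ by a power of $a$ moves its non-trivial state to
any other vertex of $A$, and conjugates that state by a power of $a$.
Such conjugations preserve $\ell$ and $G'$, so the claim holds for all
$v\in A$.

(2) Let $y=a\tau a^{-1}$. By \eqref{rec2},
$y=\pl a^{-1},\tau a^{-1},a^{-1}\pr\sigma$. Since $\Delta(\tau)=\tau^3$,
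all three states of $y^{-1}\tau^3y$ equal $a\tau a^{-1}$. That is,
$\Delta(y)=y^{-1}\tau^3y$. As $\Delta$ is a homomorphism,
$$
\Delta^{e+1}(y)=\Delta^e(y)^{-1}\,\tau^{3^{e+1}}\,\Delta^e(y).
$$
By induction, $\Delta^e(y)\in G$ and $\ell(\Delta^e(y))\le3^{e+1}$. Also
$\Delta^e(\tau)=\tau^{3^e}$.

An element $g\in\ker\chi$ is a product of $\ell(g)$ conjugates of
$\tau^{\pm1}$ by powers of $a$. The three conjugates of $\tau$ are
$\tau$, $y$ and $a^{-1}\tau a=(y\tau)^{-1}$. So $g$ is a product of at
most $2\ell(g)$ elements $\tau^{\pm1},y^{\pm1}$.
\end{proof}

\subsection{Length reduction of words}
For a word $w$ in $a^{\pm1},t^{\pm1}$, or in $a^{\pm1},\tau^{\pm1}$, let
$|w|$ be the number of its letters other than $a^{\pm1}$. Its
\emph{reduction up to level $s$} is
$$
\delta_s(w)=|w|-\ell_s(w)\ge0.
$$
It is non-decreasing in $s$, and it is superadditive:
$\delta_s(ww')\ge\delta_s(w)+\delta_s(w')$.

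The next lemma is a variant of the description in~\cite{bp} of the words
without length reduction.

\begin{lemma}\label{few}
For every $g\in G$, the states $g|_v$, $v\in A^2$, are represented by
words $W_v$ of the form \eqref{word} such that $\sum_v|W_v|\le\ell(g)$,
and which together contain at most $C(1+\ell(g)-\ell_2(g))$ letters
$a^{\pm1}$.
\end{lemma}
\begin{proof}
The statement does not depend on the choice of recursion, and we use
\eqref{rec1}. Let $w$ be a word in $a^{\pm1},t^{\pm1}$ representing $g$,
with $|w|=\ell(g)$. Cut off repeatedly the shortest prefix with
$\delta_2>0$. By superadditivity this happens at most $\delta_2(w)$
times. Separating the last letter of each such prefix, we write $w$ as a
product of at most $2\delta_2(w)+1$ words with $\delta_2=0$. It suffices
to show that, if $\delta_2(u)=0$, then the states of $u$ on level $2$ are
represented by words \eqref{word} of total length $|u|$, with boundedly
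many letters $a^{\pm1}$.

Write $u=t_{c_1}^{\varepsilon_1}\cdots t_{c_n}^{\varepsilon_n}a^e$, with
$\varepsilon_j=\pm1$ and $c_{j+1}\ne c_j$. The exponents of $a$ between
consecutive letters $t^{\pm1}$ are the numbers $c_j-c_{j+1}=\pm1$. A
subword $t_c^{\pm1}t_{c+1}^{\pm1}t_c^{\pm1}$ has $\delta_1>0$, because
its state at $c-1$ is a power of $t$. Therefore:
\begin{itemize}
\item[$(*)$] in a word with $\delta_1=0$, the exponents of $a$ between
consecutive letters $t^{\pm1}$ change sign at most once.
\end{itemize}
After cutting $u$ once, we may assume that these exponents are constant.
Then $c_j$ runs cyclically through $A$. Computed letter by letter, each
of the three states of $u$ is a word that alternates between $t^{\pm1}$
and $a^{\pm1}$. Its exponents of $t$ form one of the three subsequences
$(\varepsilon_j)_{j\equiv\rho\bmod3}$, and so do its exponents of $a$.
Each subsequence gives the exponents of $a$ in exactly one state.

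These three words have $\delta_1=0$. By $(*)$, and allowing for the two
ends, each subsequence changes sign at most three times. So each state of
$u$ is a product of at most seven alternating words in which the
exponents of $a$ are constant and the exponents of $t$ are constant. By
the description just given, a state of such a word alternates between
$t^\varepsilon$ and $a^\varepsilon$ for a single $\varepsilon$. It is
thus of the form $a^{e'}\tau^xa^{e''}$, where $|x|$ is its number of
letters $t^{\pm1}$.
\end{proof}

We return to \eqref{rec2}. The following lemma says that a short word
between two long runs either can be slid along them, or causes much
length reduction.

\begin{lemma}\label{dichotomy}
Let $i\ge1$ and $q=(i+1)^2$. Let $u$ be a word \eqref{word} with fewer
than $2^i$ letters $a^{\pm1}$, all of whose runs have length at most
$3^{i^2}$. Then either $u$ commutes with $\tau^{3^{i^2+i}}$, or
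$$
\delta_q\bigl(\tau^{\varepsilon3^q}\,u\,\tau^{\varepsilon'3^q}\bigr)\ge2^{i-1}
\qquad\text{for all }\varepsilon,\varepsilon'\in\{\pm1\}.
$$
\end{lemma}
\begin{proof}
On level $i^2$, the states of each run have length at most $1$, so those
of $u$ have length at most $2^i$. By \eqref{contract}, the states of $u$
on level $i^2+i$ have length at most $1$. If they are all powers of
$\tau$, then $u$ commutes with $\Delta^{i^2+i}(\tau)=\tau^{3^{i^2+i}}$.
Otherwise, let $h$ be one of them which is not a power of $\tau$.

For every $g\in G$, the function $c\mapsto\chi(g|_c)$ on $A$ is affine
with slope $\chi(g)$. Indeed this holds for $a$ and $\tau^{\pm1}$, and it
is preserved under products. So if $\chi(g)\ne0$, then $\chi$ is non-zero
on two of the three states of $g$. If $\chi(h)=0$, then
$h=a^e\tau^xa^{-e}$ with $e,x\in\{\pm1\}$, and
$$
\chi(h|_c)=\chi(a^e|_c)-\chi(a^e|_{c+x})=-ex\ne0\qquad\text{for all }c\in A.
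$$
In all cases, $\chi$ is non-zero on at least $2^i$ states of $h$ on level
$i$. At most one of them has positive length. Hence at least $2^{i-1}$
states of $u$ on level $i^2+2i=q-1$ are equal to $a^{\pm1}$.

Let $U=\tau^{\varepsilon3^q}u\tau^{\varepsilon'3^q}$. For $v\in A^{q-1}$
we have $U|_v=\tau^{3\varepsilon}\,u|_v\,\tau^{3\varepsilon'}$, so
$\ell_1(U|_v)\le6+\ell(u|_v)$. If $u|_v=a^{\pm1}$, the three states of
$U|_v$ are $\tau^\varepsilon b\tau^{\varepsilon'}$, with
$b\in\{1,a,a^{-1}\}$. One of them has length at most $1$: take $b=1$ if
$\varepsilon'=-\varepsilon$, and $b=a^{-\varepsilon}$ otherwise, noting
that $\tau a^{-1}\tau=t^{-1}a$. So $\ell_1(U|_v)\le5$ for these $v$.
Summing over all $v$ gives $\ell_q(U)\le|U|-2^{i-1}$.
\end{proof}

\begin{lemma}\label{size}
Let $W$ be a word \eqref{word} with $|W|\le n$, where $n\ge2$. The
element $g$ that it represents satisfies
$$
\kappa(g)\le C\Bigl(m+\log n+\sum_{i\ge1}i2^{-i}\delta_{(i+1)^2}(W)\Bigr).
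$$
\end{lemma}
\begin{proof}
Among the words representing $g$ with the same exponents $e_1,\dots,e_m$
and of length at most $|W|$, choose one for which $(|x_0|,\dots,|x_m|)$
is lexicographically least. This does not increase any $\delta_s$, so we
may assume that it is $W$.

Let $M_i$ be the number of runs of length at least $3^{i^2}$. Then
$M_i\le m+1$, and $M_i=0$ for $i>I:=\lfloor\sqrt{\log_3n}\rfloor$. The
size of $W$ is at most $2(m+1)+\Sigma$, where
$\Sigma=\sum_{i=1}^I(2i+1)M_i$.

Fix $i\ge1$, put $q=(i+1)^2$, and call a run \emph{long} if it has length
at least $3^q$. There are at least $M_{i+1}-1$ subwords $u$ lying between
two consecutive long runs. At most $M_i-M_{i+1}$ of them contain a run of
length at least $3^{i^2}$, and at most $2^{-i}m$ of them contain $2^i$ or
more letters $a^{\pm1}$. Lemma~\ref{dichotomy} applies to the others.

None of these commutes with $\tau^{3^{i^2+i}}$. Otherwise we could move
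$3^{i^2+i}$ letters from the preceding long run to the following one,
without increasing $|W|$, and this would contradict minimality. So each
of them, together with $3^q$ letters on either side, has
$\delta_q\ge2^{i-1}$. If we keep every second one, these enlarged
subwords are disjoint. By superadditivity, the number of remaining $u$ is
therefore at most $4\cdot2^{-i}\delta_q(W)$. Altogether,
$$
2M_{i+1}\le M_i+1+2^{-i}\bigl(m+4\delta_{(i+1)^2}(W)\bigr).
$$
Multiply by $(2i+3)/2$, which is at most $\frac56(2i+1)$, and sum over
$1\le i<I$. We get
$$
\Sigma\le3M_1+\tfrac56\Sigma+
C\Bigl(I^2+m+\sum_{i\ge1}i2^{-i}\delta_{(i+1)^2}(W)\Bigr),
$$
and the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{structure}}
(1) Let $\phi$ depend only on $\xi_e,\dots,\xi_{e+d-1}$, with $e+d<p$,
and view it as a function on $A^d$. Every move arises in this way, with
$e=0$ and $d=p-1$. Since $\tau$ is the adding machine,
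$$
[p,\phi]=\Delta^e(g),\qquad\text{where}\quad
g=\prod_{v\in A^d}\iota_v(\tau^3)^{3^{p-e-d-1}\phi(v)}.
$$
We have $\tau^3\in G'$ and $\ell(\tau^3)\le3$. By Lemma~\ref{lifts}(1),
$g\in G'\subset\ker\chi$ and
$\ell(g)\le4\cdot2^d\,3^{p-e-d-1}\|\phi\|$. By Lemma~\ref{lifts}(2),
$[p,\phi]$ belongs to $G$ and has length at most
$8\cdot3^p(2/3)^d\|\phi\|$.

(2) Apply Lemma~\ref{size} to the nine words $W_v$ of Lemma~\ref{few},
and add up. For every $s$ we have
$\sum_v\delta_s(W_v)\le\ell(g)-\ell_{s+2}(g)$. The total number of
letters $a^{\pm1}$ is at most $C(1+\ell(g)-\ell_6(g))$, which is absorbed
by $C\log n$ and the term $i=1$ of the sum. \qed

\end{document}
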